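# Sharp unconditional well-posedness of the modified KdV equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the real modified KdV equation, focusing or defocusing, is unconditionally globally well-posed in $H^s(\mathbb T)$ and in $H^s(\mathbb R)$ for all $s\ge 1/6$. This is the whole range in which $H^s\subset L^3_{\rm loc}$. The previous ranges were $s\ge1/3$ on the circle and $s>1/4$ on the line. Below $1/6$, distributional solutions remain unique throughout the known well-posedness ranges: $s\ge0$ on the circle and $s>-1/2$ on the line. For the focusing equation on the circle, uniqueness holds among all distributional solutions in $L^3_{t,x}$.

## 1. Introduction

We study real-valued solutions of
$$u_t+u_{xxx}=2\sigma(u^3)_x,\qquad \sigma=1\ \text{(defocusing)}\quad\text{or}\quad\sigma=-1\ \text{(focusing)},\tag{1.1}$$
on $\mathbb R$ or on $\mathbb T=\mathbb R/2\pi\mathbb Z$. The normalization of Kwon and Oh [13] reduces to (1.1) under $u\mapsto u(t,-x)/\sqrt6$. We regard functions on $\mathbb T$ as periodic functions on $\mathbb R$. For functions of $(t,x)$, the notation $L^p_{\rm loc}$ means $L^p([0,T]\times[-L,L])$ for every $L$.

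**Definition.** A *weak solution* on $[0,T]$ is a real-valued $u\in C([0,T];\mathcal D'(\mathbb R))\cap L^3_{\rm loc}$ that satisfies (1.1) in $\mathcal D'((0,T)\times\mathbb R)$.

The condition $u\in L^3_{\rm loc}$ says only that the nonlinearity is locally integrable. It is automatic for $u\in L^\infty_tH^s_x$ when $s\ge1/6$. *Unconditional* uniqueness in $H^s$ means uniqueness among all solutions in $C([0,T];H^s)$, with no auxiliary space.

### Previous results

On the circle, Kwon and Oh [13] proved unconditional well-posedness for $s\ge1/2$. The best previous result is $s\ge1/3$, due to Molinet, Pilod and Vento [18]. On the line, the same authors obtained $s>1/3$ [17], and Kwon, Oh and Yoon [14] obtained $s>1/4$.

Ouyang [19] recently proved uniqueness in $C_tL^2(\mathbb R)$ for *Green solutions* of the defocusing equation on the line. These are defined by evolution identities for the diagonal Green function of the Lax operator, rather than by (1.1).

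In the opposite direction, Gismondi, Ma, Pathak and Radu [10] constructed nonzero generalized solutions in $\bigcap_{s<1/6}C_tH^s(\mathbb T)$ with zero initial data. For these, the cubic term is defined by a Fourier series. They conjectured [10, Conjecture 1.1] that the generalized KdV equation with nonlinearity $(u^k)_x$ is unconditionally well-posed in $H^s(\mathbb T)$ for $s\ge\frac12-\frac1k$.

Continuous extensions of the smooth flow are known at lower regularity. We use the following two results, but not in the proof of the uniqueness theorem, Theorem 1.2.

**(F1)** For $s\ge0$ and $T>0$, the solution map for smooth periodic data extends to a continuous map $H^s(\mathbb T)\to C([0,T];H^s(\mathbb T))$. See Bourgain [4] and Colliander–Keel–Staffilani–Takaoka–Tao [7] for $s\ge1/2$, Kappeler–Topalov [12] for $\sigma=1$, and Forlano [9] for $0\le s<1/2$ and both signs.

**(F2)** (Harrop-Griffiths–Killip–Vişan [11, §1].) For $s>-1/2$ and $T>0$, the solution map for Schwartz data extends to a continuous map $H^s(\mathbb R)\to C([0,T];H^s(\mathbb R))$. If $-1/2<s<0$ and $\chi\in C_c^\infty(\mathbb R)$, then Schwartz solutions satisfy $\|\chi u\|_{L^2(0,T;H^{s+1})}\le C(s,\chi,T,\|u(0)\|_{H^s})$.

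### New results

**Theorem 1.1.** *Let $\sigma=\pm1$ and $T>0$. Let $H^s$ denote either $H^s(\mathbb T)$ with $s\ge0$, or $H^s(\mathbb R)$ with $s>-1/2$. For every real $u_0\in H^s$ there is exactly one weak solution $u\in L^\infty(0,T;H^s)$ with $u(0)=u_0$. It is the solution given by (F1) or (F2), so it lies in $C([0,T];H^s)$ and depends continuously on $u_0$.*

*In particular, (1.1) is unconditionally globally well-posed in $H^s(\mathbb T)$ and $H^s(\mathbb R)$ for every $s\ge1/6$.*

This proves the case $k=3$ of the conjecture in [10], including the endpoint. If the generalized solutions of [10] are admitted, the exponent $1/6$ cannot be lowered on the circle.

The uniqueness assertion is a special case of a theorem that requires neither decay nor periodicity.

**Theorem 1.2.** *Let $u,\tilde u$ be weak solutions on $[0,T]\times\mathbb R$. Suppose that both satisfy*
$$\Big|\int_x^y u(t,\xi)\,d\xi\Big|\le\omega(|x-y|)\quad\text{for a.e. }t\text{ and all }x,y,\tag{U}$$
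*for some nondecreasing $\omega:[0,\infty)\to[0,\infty)$ with $\omega(0+)=0$. If $u(0)=\tilde u(0)$, then $u=\tilde u$.*

Condition (U) holds in $L^\infty_tH^s_x$ for every $s>-1/2$, on the line and on the circle. Indeed, $\|1_{[x,y]}\|_{H^{-s}}\lesssim|x-y|^{s+1/2}$ for $-1/2<s\le0$ and $|x-y|\le1$. It also holds for bounded solutions; compare the theorem of Chapouto, Killip and Vişan [6] for KdV.

On the circle, even less is needed.

**Theorem 1.3.** *Let $u$ be a weak solution on $[0,T]\times\mathbb T$. If $\sigma=-1$, assume nothing more. If $\sigma=1$, assume*
$$\operatorname*{ess\,sup}_t\ \sup_{|x-y|\le2\pi}\Big|\int_x^yu(t,\xi)\,d\xi\Big|<\infty,\tag{1.2}$$
*which holds, for example, if $u\in L^\infty_tL^1_x$. Then $u(0)\in L^2(\mathbb T)$, and $u$ is the solution given by (F1).*

Thus the periodic focusing problem with datum $u_0\in\mathcal D'(\mathbb T)$ has a weak solution if and only if $u_0\in L^2(\mathbb T)$, and that solution is unique. We do not know whether (1.2) can be dropped in the defocusing case.

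### Method and credit

We conjugate the AKNS Lax pair [1] by the exponential of a primitive of $u$. In this gauge, mollifying a weak solution produces a curvature error proportional to $\rho_\varepsilon*u^3-(\rho_\varepsilon*u)^3$, with no derivative on it. This tends to zero in $L^1_{\rm loc}$. Hence a weak solution satisfying (U) has a fundamental matrix $\Phi(t,x,\lambda)$ that is entire in $\lambda$ (Section 2). We find the asymptotics of its Weyl solutions in Section 3. In Section 4, a Phragmén–Lindelöf argument shows that $\Phi\tilde\Phi^{-1}=I$ for two solutions with the same datum.

Several ingredients have precedents.

- The mollification is in the spirit of Constantin–E–Titi [8].
- Invariance of Weyl solutions is well known for classical solutions; see, for example, [15].
- Ouyang [19] also extracts space-time bounds for rough solutions from a microscopic conservation law.
- The Liouville argument is modelled on proofs of the Borg–Marchenko theorem such as Bennewitz's [3]. Zhang [21] uses a related comparison of transfer matrices for regular bounded solutions of the defocusing NLS hierarchy.
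- The subtraction of a Cauchy integral in Section 4.2 is inspired by de Branges' proof of his ordering theorem [5].

## 2. A Lax pair for weak solutions

Put $q=u$ if $\sigma=1$, and $q=iu$ if $\sigma=-1$. In both cases
$$q_t+q_{xxx}=2(q^3)_x,\qquad q^2=\sigma u^2.$$
Fix $\rho\in C_c^\infty(-1,1)$ with $\rho\ge0$ and $\int\rho=1$, and write $\rho_h=h^{-1}\rho(\cdot/h)$. Let $w(t)$ be the primitive of $q(t)$ normalized by
$$\int w(t)\rho\,dx=\int_0^t\!\!\int(2q^3\rho-q\rho'')\,dx\,dt'.$$
Then $w\in C([0,T];\mathcal D')$ and
$$w_x=q,\qquad w_t+w_{xxx}=2q^3.\tag{2.1}$$
Indeed, the difference of the two sides of the second equation has zero $x$-derivative and zero average against $\rho$. The function $w$ is real if $\sigma=1$ and purely imaginary if $\sigma=-1$.

The spatial mollification $w^\varepsilon=\rho_\varepsilon*w$ is absolutely continuous in $t$ with values in $C^k[-L,L]$, for all $k$ and $L$. With $q^\varepsilon=w^\varepsilon_x$, we have
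$$R^\varepsilon:=w^\varepsilon_t+w^\varepsilon_{xxx}-2(q^\varepsilon)^3=2\rho_\varepsilon*q^3-2(q^\varepsilon)^3\longrightarrow0\quad\text{in }L^1_{\rm loc}.\tag{2.2}$$

Define
$$J=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad \Omega=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\qquad S=\begin{pmatrix}0&e^{-2w}\\e^{2w}&0\end{pmatrix}.$$
Then $S^2=J^2=I$, $SJ=-JS$ and $\partial S/\partial w=2SJ$. For $\lambda\in\mathbb C$, set
$$V=(2\lambda q^2-4\lambda^3)S-4\lambda^2qJ-2\lambda q_xSJ,\qquad B=(6\lambda q^2-3\lambda^3)S-6\lambda^2qJ.$$

We first compute with $w^\varepsilon$ in place of $w$, omitting the superscript. We have
$$\lambda[S,V]=-8\lambda^3qSJ-4\lambda^2q_xJ,\qquad V_x=\lambda[S,V]+\lambda(4q^3-2q_{xx})SJ.$$
Therefore $\lambda S_t-V_x+\lambda[S,V]=2\lambda R\,SJ$.

Let $Y$ be an invertible solution of $Y_x=\lambda SY$ that is absolutely continuous in $t$. Then
$$Y_{xx}=(2\lambda qSJ+\lambda^2)Y,\qquad Y_{xxx}=(B-V)Y.$$
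It follows that
$$K:=Y^{-1}(Y_t-VY)=Y^{-1}(Y_t+Y_{xxx}-BY)\quad\text{satisfies}\quad K_x=2\lambda R\,Y^{-1}SJY.\tag{2.3}$$

From here to the end of Section 4 we assume (U), with $\omega>0$ on $(0,\infty)$. By weak continuity and the Arzelà–Ascoli theorem, $w$ is jointly continuous and $w(t,\cdot)$ has modulus of continuity $\omega$ for every $t$. We subtract a constant so that $w(0,0)=0$. Then $w(0,\cdot)$ is determined by $u(0)$.

**Proposition 2.1.** *For each $\lambda\in\mathbb C$ there is a unique continuous $\Phi:[0,T]\times\mathbb R\to\mathbb C^{2\times2}$ with $\Phi(0,0)=I$ such that, in distributions,*
$$\Phi_x=\lambda S\Phi,\qquad \Phi_t+\Phi_{xxx}=B\Phi.\tag{2.4}$$
*It has determinant $1$, is entire in $\lambda$, and equals $I$ when $\lambda=0$. Locally uniformly in $(t,x)$, it satisfies $\|\Phi\|\le Ce^{C|\lambda|^3}$.*

*Proof.* Fix $\Lambda\ge1$ and let $|\lambda|<\Lambda$. Put $W=\sup_{[0,T]\times[-2,2]}|w|$ and $h=e^{-2W}/(4\Lambda)$. Let $X$ solve $X_x=\lambda SX$ with $X(t,0)=I$. For $|x|\le h$ we have $\|X-I\|\le e^{1/4}-1<1/2$. Hence
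$$Y=X\Big(\int X\rho_h\,dx\Big)^{-1}$$
is well defined. It satisfies $\int Y\rho_h\,dx=I$, and $\|Y\|\le3$ for $|x|\le h$. Set
$$A(t)=-\int(Y\rho_h'''+BY\rho_h)\,dx.$$
Since $\|B\|\le C(\Lambda^3+\Lambda|q|^2)$ for $|x|\le1$, we have
$$\int_0^T\|A\|\,dt\le C\Lambda^3.\tag{2.5}$$

For $\varepsilon<1$, define $Y^\varepsilon$ and $A^\varepsilon$ from $w^\varepsilon$ in the same way, and define $K^\varepsilon$ by (2.3). Then $Y^\varepsilon\to Y$ locally uniformly, $B^\varepsilon\to B$ in $L^1_{\rm loc}$, and $A^\varepsilon\to A$ in $L^1(0,T)$.

Because $\int Y^\varepsilon_t\rho_h\,dx=0$, we have $A^\varepsilon=\int Y^\varepsilon K^\varepsilon\rho_h\,dx$. Thus
$$K^\varepsilon(t,x)-A^\varepsilon(t)=\int Y^\varepsilon(t,y)\big(K^\varepsilon(t,x)-K^\varepsilon(t,y)\big)\rho_h(y)\,dy.$$
By (2.2) and (2.3), this tends to zero in $L^1(0,T;L^\infty[-L,L])$ for every $L$. Also $\operatorname{tr}K^\varepsilon=\partial_t\log\det Y^\varepsilon$, since $V$ is traceless. Passing to the limit gives
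$$Y_t+Y_{xxx}-BY=YA,\qquad \det Y(t)=\det Y(0)\exp\int_0^t\operatorname{tr}A.$$
Let $Z$ solve $Z'=-AZ$ with $Z(0)=Y(0,0)^{-1}$. Then $\Phi=YZ$ solves (2.4), and $\det\Phi=1$.

Conversely, any continuous solution of (2.4) has the form $YZ$ with $Z=\int\Phi\rho_h\,dx$. Testing the second equation against $\rho_h$ gives $Z'=-AZ$. This proves uniqueness.

The construction is holomorphic in $|\lambda|<\Lambda$, so uniqueness shows that $\Phi$ is entire. The growth bound follows from (2.5) and Gronwall's inequality, with $\Lambda=1+|\lambda|$. When $\lambda=0$, the constant $I$ solves (2.4). ∎

Uniqueness gives three symmetries. Put $\Gamma=\operatorname{diag}(1,i)$.

- **(S1)** $\Phi(t,x,-\lambda)=J\Phi(t,x,\lambda)J$, because $JSJ=-S$.
- **(S2)** If $\sigma=-1$ and $\lambda\in i\mathbb R$, then $\Phi\in SU(2)$. Indeed, $\lambda S$ and $B$ lie in $\mathfrak{su}(2)$, so $\Phi=\Omega\overline\Phi\Omega^{-1}$, and $\det\Phi=1$.
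- **(S3)** If $\sigma=1$ and $\lambda\in i\mathbb R$, then $\Gamma\Phi\Gamma^{-1}$ is real, because $\Gamma\lambda S\Gamma^{-1}$ and $\Gamma B\Gamma^{-1}$ are real.

## 3. Weyl solutions

For a nonzero solution $\phi=(f,g)^\top$ of $\phi_x=\lambda S\phi$, define its *slope* by $m=e^{-2w}g/f$. Where $f\ne0$ we have $f_x=\lambda mf$. If moreover $q=w_x$ is locally integrable, then
$$m_x=\lambda(1-m^2)-2qm.\tag{3.1}$$
For $0<\theta\le1/2$, let
$$\Sigma_\theta=\{\lambda:\operatorname{Re}\lambda\ge\theta|\lambda|,\ |\lambda|\ge\Lambda_\theta\},$$
where $\Lambda_\theta$ is a large constant depending only on $\theta$ and $\omega$.

### 3.1. Fixed time

**Lemma 3.1.** *Let $w:\mathbb R\to\mathbb C$ have modulus of continuity $\omega$, and let $\lambda\in\Sigma_\theta$.*

*(a) For each sign there is a solution $\phi_\pm$, unique up to a constant factor, whose slope satisfies $|m_\pm\mp1|\le\theta/8$ on $\mathbb R$. In fact $|m_\pm\mp1|\le C\theta^{-1}\omega(1/|\lambda|)$. Moreover, $e^{wJ}\phi_\pm$ decays exponentially as $x\to\mp\infty$.*

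*(b) If a solution has $|m(0)\mp1|\le\theta/8$, then for $\pm x\ge0$ it satisfies $|m\mp1|\le1/2$ and $|m-m_\pm|\le Ce^{-\theta|\lambda||x|}$.*

*Proof.* The map $\phi\mapsto J\phi(-\cdot)$ replaces $w$ by $w(-\cdot)$ and $m$ by $-m(-\cdot)$. So it suffices to treat the upper sign.

Let $\delta=\omega(1/|\lambda|)$. Choose $\Lambda_\theta$ so that $\delta\le c\theta^2$ for a small absolute constant $c$. The average $v(x)=|\lambda|\int_x^{x+1/|\lambda|}w$ satisfies $|v-w|\le\delta$ and $|v'|\le|\lambda|\delta$. The function
$$p=e^{-2v}g/f-1=e^{2(w-v)}m-1$$
solves
$$p'=-2v'(1+p)+\lambda\big(e^{2(w-v)}-e^{-2(w-v)}(1+p)^2\big)=\lambda\big(-2p-p^2+e(x,p)\big).$$
Here $|e|+|\partial_pe|\le C_0\delta$ for $|p|\le1$. Conversely, each solution $p$ determines $\phi$ up to a factor.

For $0<|p|\le1$ we have
$$|p|'\le|\lambda|\big(-2\theta|p|+|p|^2+C_0\delta\big).$$
Hence every disc $|p|\le r$ with $C_0\delta/\theta\le r\le\theta/4$ is forward invariant. Two solutions in the disc $|p|\le\theta/4$ satisfy
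$$|p_1-p_2|'\le-\theta|\lambda||p_1-p_2|.$$
Therefore the solutions with $p(-j)=0$ converge, as $j\to\infty$, to a solution on $\mathbb R$ with $|p|\le C_0\delta/\theta$. It is the only solution that stays in $|p|\le\theta/4$ on all of $\mathbb R$. Since $m=1+p+O(\delta)$, the claims about slopes follow.

Finally, $e^{wJ}\phi_+=e^wf_+\cdot(1,m_+)^\top$, and
$$(\log|e^vf_+|)'=\operatorname{Re}(v'+\lambda m_+)\ge\theta|\lambda|/2.$$
This gives the decay. ∎

**Lemma 3.2.** *If also $q=w_x\in L^2_{\rm loc}(\mathbb R)$, then $\lambda(m_\pm\mp1)\to-q$ in $L^2_{\rm loc}(\mathbb R)$ as $\lambda\to\infty$ in $\Sigma_\theta$. For the function $w(t,x)$ of Section 2, the same convergence holds in space-time $L^2_{\rm loc}$.*

*Proof.* By reflection it suffices to treat $m_+$. By (3.1), the function $r=(m_+-1)/(m_++1)$ solves $r_x+2\lambda r=-q(1-r^2)$. Therefore
$$2\lambda r(x)=2\lambda e^{-2\lambda}r(x-1)-\int_0^12\lambda e^{-2\lambda y}\,[q(1-r^2)](x-y)\,dy.$$
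The kernels $2\lambda e^{-2\lambda y}1_{[0,1]}(y)$ form an approximate identity, with $L^1$ norms at most $1/\theta$. By Lemma 3.1, $r\to0$ uniformly. Hence $2\lambda r\to-q$ in either of the stated spaces. Now use $m_+-1=2r/(1-r)$. ∎

### 3.2. Time evolution

**Lemma 3.3.** *Let $\lambda\ne0$, and let $\phi=\Phi c$ with $c\in\mathbb C^2\setminus\{0\}$. Suppose that $n=m-1$ satisfies $|n|\le1/2$ on a rectangle in $[0,T]\times\mathbb R$. Let $\ell$ be a continuous logarithm of $f$ there. Then, in distributions on the interior of the rectangle,*
$$\ell_t+4\lambda^3=-\lambda n_{xx}+\lambda^2\big(n^2\alpha(n)\big)_x+6\lambda\big(q^2m-\lambda^2n^2\beta(n)\big).\tag{3.2}$$
*Here $\alpha$ and $\beta$ are fixed holomorphic functions on the unit disc, and $\beta(0)=1$.*

*Proof.* By (2.4), $f_t+f_{xxx}=F$, where
$$F=\big((6\lambda q^2-3\lambda^3)m-6\lambda^2q\big)f\in L^1_{\rm loc}.$$
The functions $f$ and $f_x$ are continuous, and $f_{xx}=\lambda^2f-2qf_x\in L^2_{\rm loc}$. We may therefore mollify $f$ in $x$, apply the chain rule and pass to the limit. This gives
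$$\ell_t=-\Big(\frac{f_{xx}}f\Big)_x-\frac{f_{xx}f_x}{f^2}+\frac Ff.$$
Substituting $f_x/f=\lambda m$ and $f_{xx}/f=\lambda m_x+\lambda^2m^2$, we obtain
$$\ell_t=-\lambda m_{xx}-\tfrac32\lambda^2(m^2)_x-\lambda^3(m^3+3m)+6\lambda q^2m-6\lambda^2q.$$
By (3.1),
$$2q=\lambda(m^{-1}-m)-(\log m)_x.\tag{3.3}$$
Using this in the last term gives
$$\ell_t=-\lambda m_{xx}+3\lambda^2\big(\log m-\tfrac12(m^2-1)\big)_x-\lambda^3(m^3+3m^{-1})+6\lambda q^2m.$$
Finally, $\log m-\frac12(m^2-1)=O(n^2)$ and $m^3+3m^{-1}=4+6n^2+O(n^3)$. ∎

If $\phi$ has slope near $-1$, we apply the lemma to $J\phi$. By (S1), this solves (2.4) with parameter $-\lambda$, and its slope is $-m$.

Let $m_\pm(t,x)$ be the slopes given by Lemma 3.1 for $w(t,\cdot)$. Define
$$c_\pm=(1,m_\pm(0,0))^\top,\qquad \phi_\pm=(f_\pm,g_\pm)^\top=\Phi c_\pm.$$
The vectors $c_\pm$ depend only on $\lambda$ and $u(0)$.

**Proposition 3.4.** *For $\lambda\in\Sigma_\theta$ and every $t\in[0,T]$, the slope of $\phi_\pm(t,\cdot)$ is $m_\pm(t,\cdot)$. For fixed $(t,x)$,*
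$$f_\pm(t,x,\lambda)=\exp\big(\pm(\lambda x-4\lambda^3t)+o(|\lambda|)\big)\quad\text{as }\lambda\to\infty\text{ in }\Sigma_\theta.\tag{3.4}$$

*Proof. Step 1: invariance.* Fix $\lambda$. Constants in this step may depend on it. Let $E_\pm(t)\subset\mathbb C^2$ be the line spanned by the vectors $c$ for which $\Phi(t,\cdot)c$ has slope $m_\pm(t,\cdot)$. It suffices to show that $E_\pm$ are locally constant.

Fix $t_0$. Choose linearly independent $c_1,c_2$ such that the slopes $m_j$ of $\phi_j=\Phi c_j$ satisfy $|m_j(t_0,0)-1|<\theta/8$. By continuity, this persists at $x=0$ for $t$ in a compact interval $\mathcal I$ that is a neighbourhood of $t_0$ in $[0,T]$. Lemma 3.1(b) gives
$$|m_j-1|\le\tfrac12,\qquad |m_1-m_2|\le Ce^{-\theta|\lambda|x}\qquad\text{on }\mathcal I\times[0,\infty).$$
Let $\ell_j$ be a continuous logarithm of $f_j$ there. Since $\partial_x\ell_j=\lambda m_j$, we have $|\ell_j|\le C(1+x)$.

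Test (3.2) for $\ell_1$ against $\rho(x-y)$, with $y\ge2$, and integrate over $\mathcal I$. Every term other than the one containing $q^2m_1$ is $O(y)$. Since $q^2=\sigma u^2$ and $\operatorname{Re}m_1\ge1/2$, we conclude that
$$\int_{\mathcal I}\!\int u^2\rho(x-y)\,dx\,dt\le Cy.$$
Now subtract the identities (3.2) for $\ell_1$ and $\ell_2$, and use this bound. For $t\in\mathcal I$ we obtain
$$\Big[\int(\ell_1-\ell_2)\rho(x-y)\,dx\Big]_{t_0}^{t}=O\big(ye^{-\theta|\lambda|y}\big).$$
Since $\partial_x(\ell_1-\ell_2)=\lambda(m_1-m_2)$ is integrable on $[0,\infty)$, the limit $\kappa=\lim_{x\to+\infty}f_1/f_2$ exists. The last estimate shows that $\kappa$ is independent of $t\in\mathcal I$.

At a fixed time $t\in\mathcal I$, write $\phi_j=a_j\psi_++b_j\psi_-$, where $\psi_\pm$ are solutions with slopes $m_\pm(t,\cdot)$. Then $a_j\ne0$, because $\phi_j$ has slope near $1$. The ratio of the first components of $\psi_-$ and $\psi_+$ tends to zero at $+\infty$. Hence $\kappa=a_1/a_2$, and $\phi_1-\kappa\phi_2$ is a multiple of $\psi_-$. Thus $E_-(t)=\mathbb C(c_1-\kappa c_2)$ for all $t\in\mathcal I$.

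The argument for $E_+$ is the same, using slopes near $-1$ and the half-line $x\le0$.

*Step 2: asymptotics.* By Step 1, Lemma 3.3 applies to $\phi_+$ on all of $[0,T]\times\mathbb R$. Take $\ell(0,0)=0$. By Lemmas 3.1 and 3.2, $n\to0$ uniformly and $\lambda n\to-q$ in $L^2_{\rm loc}$. So $\lambda n$ and $\lambda^2n^2\alpha(n)$ are bounded in $L^1_{\rm loc}$, and
$$q^2m-\lambda^2n^2\beta(n)\longrightarrow0\quad\text{in }L^1_{\rm loc}.$$
Testing (3.2) against $\rho$ therefore gives
$$\int\big(\ell(t,y)-\ell(0,y)\big)\rho(y)\,dy=-4\lambda^3t+o(|\lambda|).$$
Since $\ell_x=\lambda+o(|\lambda|)$ uniformly, (3.4) follows for $f_+$. For $f_-$, apply the same argument to $J\phi_-$ with parameter $-\lambda$. In that case $n=-m_--1$, and $(-\lambda)n\to-q$ by Lemma 3.2. ∎

## 4. Proof of Theorem 1.2

Call a ray from the origin in the $\lambda$-plane *admissible* if it is not contained in $i\mathbb R$.

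**Lemma 4.1.** *Let $F$ be entire, with $|F(\lambda)|\le Ce^{C|\lambda|^3}$. Then $F$ is constant in each of the following cases.*

*(a) $F=o(|\lambda|)$ along every admissible ray.*

*(b) $\log^+|F|=o(|\lambda|)$ along every admissible ray, and $F$ is bounded on $i\mathbb R$.*

*Proof.* By the Phragmén–Lindelöf principle, a function of this growth that is bounded on the sides of a sector of opening $\pi/4$ is bounded in the sector.

For (a), apply this to $(F(\lambda)-F(0))/\lambda$ and the rays $\arg\lambda=\pi/8+k\pi/4$. This entire function is bounded and tends to zero along a ray, so it vanishes.

For (b), apply it to $e^{-\varepsilon\lambda}F$ and the rays $\arg\lambda=k\pi/4$ with $|k|\le2$. This function is bounded in the right half-plane, and hence is bounded there by $\sup_{i\mathbb R}|F|$. Let $\varepsilon\downarrow0$, and argue in the same way in the left half-plane. Liouville's theorem completes the proof. ∎

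Let $u,\tilde u$ be as in Theorem 1.2, and mark the objects attached to $\tilde u$ with a tilde. Since $u(0)=\tilde u(0)$, we have $c_\pm=\tilde c_\pm$. Fix $(t,x)$ and put
$$P(\lambda)=\Phi(t,x,\lambda)\tilde\Phi(t,x,\lambda)^{-1}.$$
This function is entire, with $\|P\|\le Ce^{C|\lambda|^3}$, $P(0)=I$ and $P(-\lambda)=JP(\lambda)J$.

It suffices to show that $P$ is constant in $\lambda$ for each $(t,x)$. Then $\Phi=\tilde\Phi$, so $S=\tilde S$. By continuity $w=\tilde w$, and hence $u=\tilde u$.

For $\lambda\in\Sigma_\theta$, let $D=\det(c_+,c_-)$, so that $|D+2|\le1/8$. We have $c_+c_-^\top-c_-c_+^\top=D\Omega$ and $\tilde\Phi\Omega\tilde\Phi^\top=\Omega$. Hence
$$P\Omega=\Phi\Omega\tilde\Phi^\top=D^{-1}\big(\phi_+\tilde\phi_-^\top-\phi_-\tilde\phi_+^\top\big).$$
Since $g_\pm=e^{2w}m_\pm f_\pm$, it follows that
$$\|P(\lambda)\|\le C\big(|f_+\tilde f_-|+|f_-\tilde f_+|\big)\qquad(\lambda\in\Sigma_\theta).\tag{4.1}$$

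### 4.1. The focusing case

By (3.4), (4.1) and the symmetry $\lambda\mapsto-\lambda$, we have $\log^+\|P\|=o(|\lambda|)$ along every admissible ray. By (S2), $P$ is unitary on $i\mathbb R$. Lemma 4.1(b), applied to each entry, shows that $P$ is constant.

### 4.2. The defocusing case

Here we use self-adjointness to improve the bound on the products in (4.1). Put $z=i\lambda$, so that $\operatorname{Re}\lambda>0$ corresponds to the upper half-plane $\mathbb C_+$. The substitution $y=\Gamma\phi$ turns $\phi_x=\lambda S\phi$ into the canonical system
$$\Omega y_x=zHy,\qquad H=\operatorname{diag}(e^{2w},e^{-2w}).$$

We use the following standard facts of Weyl theory [20, Chapter 3]. Since $\operatorname{tr}H\ge2$, both ends are in the limit point case. Thus for $z\in\mathbb C_+$ there is, up to a factor, exactly one solution with $y^*Hy$ integrable near $\mp\infty$. Its ratio $\mu_\pm=y_2/y_1$ is holomorphic in $z\in\mathbb C_+$, and $\pm\operatorname{Im}\mu_\pm>0$.

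Since $y^*Hy=|e^{wJ}\phi|^2$, Lemma 3.1(a) gives
$$\mu_\pm(t,x,z)=ie^{2w(t,x)}m_\pm(t,x)\qquad(z\in i\Sigma_\theta).\tag{4.2}$$

**The common Weyl matrix.** With $\mu_\pm$ evaluated at $t=x=0$, set
$$M(z)=\frac1{\mu_--\mu_+}\begin{pmatrix}1&\frac12(\mu_++\mu_-)\\ \frac12(\mu_++\mu_-)&\mu_+\mu_-\end{pmatrix}.$$
This matrix is the same for $u$ and $\tilde u$. It has nonnegative imaginary part, because for real $\xi$,
$$(\xi,1)M(\xi,1)^\top=\Big(\frac1{\xi+\mu_+}-\frac1{\xi+\mu_-}\Big)^{-1}\in\mathbb C_+.$$
So it has a Herglotz representation
$$M(z)=M_0+M_1z+\int_{\mathbb R}\Big(\frac1{\xi-z}-\frac\xi{1+\xi^2}\Big)d\tau(\xi).\tag{4.3}$$
Here $M_0,M_1$ are real symmetric matrices. The measure $\tau$ takes values in the real positive semidefinite matrices, and $\int(1+\xi^2)^{-1}d\operatorname{tr}\tau<\infty$. Formula (4.3) defines $M$ on $\mathbb C\setminus\mathbb R$.

Let $x'\le x$. Let $a(z)^\top$ be the first row of $\Gamma\Phi(t,x')\Gamma^{-1}$, and let $b(z)^\top$ be the first row of $\Gamma\tilde\Phi(t,x)\Gamma^{-1}$. These are entire and bounded by $Ce^{C|z|^3}$. By (S3), they are real on $\mathbb R$. Define
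$$h_1=a^\top Ma,\qquad h_2=b^\top Mb,\qquad N=a^\top\big(M+\tfrac12\Omega\big)b.$$
For $z\in i\Sigma_\theta$ we have $M+\frac12\Omega=(iD)^{-1}(\Gamma c_+)(\Gamma c_-)^\top$. Hence
$$N=\frac{f_+(t,x')\,\tilde f_-(t,x)}{iD},\qquad h_1=\frac{f_+(t,x')f_-(t,x')}{iD}.\tag{4.4}$$
Since $\det\Phi=1$, Proposition 3.4 and (4.2) give $iD=f_+f_-(\mu_--\mu_+)$ at $(t,x')$. The same holds for $\tilde u$ at $(t,x)$. Therefore
$$h_1=\frac1{(\mu_--\mu_+)(t,x',z)},\qquad h_2=\frac1{(\tilde\mu_--\tilde\mu_+)(t,x,z)}.$$
By analytic continuation, these two formulas hold on all of $\mathbb C_+$. So $h_1$ and $h_2$ are Herglotz functions. By (4.2), they are bounded on each $i\Sigma_\theta$.

**The mixed measure.** For any entire vector functions $a,b$ and any $L>0$, formula (4.3) shows that
$$a(z)^\top M(z)b(z)-\int_{(-L,L)}\frac{a(\xi)^\top d\tau(\xi)\,b(\xi)}{\xi-z}\quad\text{extends holomorphically across }(-L,L).\tag{4.5}$$
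By Stieltjes inversion, the Herglotz measures of $h_1$ and $h_2$ are therefore $a^\top d\tau\,a$ and $b^\top d\tau\,b$.

Put $d\nu=a^\top d\tau\,b$. Positivity of $\tau$ gives $2|d\nu|\le a^\top d\tau\,a+b^\top d\tau\,b$. Consequently
$$\int\frac{|d\nu(\xi)|}{|\xi-z|^2}\le\frac{\operatorname{Im}(h_1+h_2)(z)}{2\operatorname{Im}z}\qquad(z\in\mathbb C_+).\tag{4.6}$$

By (4.5), the function
$$E(z)=N'(z)-\int\frac{d\nu(\xi)}{(\xi-z)^2}$$
extends to an entire function, and $E(\bar z)=\overline{E(z)}$. From (4.3), and from (4.6) at $z=i$, we get
$$|E(z)|\le C|\operatorname{Im}z|^{-2}e^{C|z|^3}.$$
Since $\log|\operatorname{Im}z|$ is locally integrable, the sub-mean value inequality for $\log|E|$ on unit discs improves this to $|E(z)|\le C'e^{C'|z|^3}$.

**Conclusion.** Suppose first that $x'<x$. By (3.4) and (4.4),
$$|N(z)|=\exp\big(-(x-x')\operatorname{Im}z+o(|z|)\big)\quad\text{in each }i\Sigma_\theta.$$
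Cauchy's estimate shows that $N'\to0$ along every ray in $\mathbb C_+$. By (4.6), the integral in the definition of $E$ also tends to zero along these rays. By conjugation, $E\to0$ along every nonreal ray. Lemma 4.1(a) gives $E\equiv0$. Therefore
$$|N'(z)|\le\frac{\operatorname{Im}(h_1+h_2)(z)}{2\operatorname{Im}z}\qquad(z\in\mathbb C_+).\tag{4.7}$$

For fixed $z$, both sides of (4.7) are continuous in $x'$. So (4.7) also holds for $x'=x$. It gives $N'=O(1/|z|)$, and hence $N=O(\log|z|)$, along every ray in $\mathbb C_+$.

By (4.4), $f_+\tilde f_-=O(\log|\lambda|)$ at $(t,x)$ along every ray in $\operatorname{Re}\lambda>0$. Exchanging $u$ and $\tilde u$ gives the same bound for $\tilde f_+f_-$. By (4.1) and symmetry, $P=O(\log|\lambda|)$ along every admissible ray. Lemma 4.1(a) shows that $P$ is constant. This completes the proof of Theorem 1.2. ∎

## 5. Proof of Theorem 1.1

Uniqueness follows from Theorem 1.2. It remains to show that the solutions in (F1) and (F2) are weak solutions. For this it suffices that the approximating smooth solutions converge in $L^3_{\rm loc}$. When $s\ge1/6$, this follows from Sobolev embedding. The arguments below cover the full range.

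**The line.** Choose $r\in(-1/2,0)$ with $r\le s$. Let $v$ be the difference of two approximating Schwartz solutions. Since $r+2/3>1/6$, interpolation gives
$$\|\chi v\|_{L^3_{t,x}}\lesssim\|\chi v\|_{L^3_tH^{r+2/3}}\le\|\chi v\|_{L^\infty_tH^r}^{1/3}\|\chi v\|_{L^2_tH^{r+1}}^{2/3}.$$
By (F2), the first factor tends to zero and the second is bounded.

**The circle.** The approximating solutions converge in $C([0,T];L^2)$. By the next lemma they are bounded in $L^4_{t,x}$, so they converge in $L^3_{t,x}$.

Molinet [16] obtained a priori bounds at the $L^2$ level in short-time Bourgain spaces. The bound we need has a direct proof by one differentiation by parts, in the spirit of [2, 13].

**Lemma 5.1.** *A smooth periodic solution with $\|u(0)\|_{L^2}=A$ satisfies*
$$\int_0^T\|u\|_{L^4}^4\,dt\le C(1+T)(A^4+A^{12}).$$

*Proof.* Use normalized measure on $\mathbb T$, and recall that the $L^2$ norm of a smooth solution is conserved. For $k_1+k_2+k_3+k_4=0$, put $a=k_1+k_3$, $b=k_2+k_3$ and $c=k_1+k_2$. Then
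$$\Xi:=\sum_{j=1}^4k_j^3=-3abc,\qquad \frac{k_4}\Xi=\frac16\Big(\frac1{ab}+\frac1{bc}+\frac1{ca}\Big)\quad\text{if }abc\ne0.$$
Let $\sum^*$ denote the sum over $abc\ne0$, and set
$$Q={\sum}^*\frac{\hat u_{k_1}\hat u_{k_2}\hat u_{k_3}\hat u_{k_4}}{i\Xi},\qquad G(x)={\sum}^*\frac{\hat u_{k_1}\hat u_{k_2}\hat u_{k_3}}{ab}\,e^{i(k_1+k_2+k_3)x}.$$
Since $\sum^*\Xi^{-2}<\infty$, Cauchy–Schwarz gives $|Q|\le CA^4$.

The equation reads $\partial_t\hat u_k=ik^3\hat u_k+2\sigma ik\,\widehat{(u^3)}_k$. By symmetry,
$$Q'={\sum}^*\hat u_{k_1}\hat u_{k_2}\hat u_{k_3}\hat u_{k_4}+4\sigma\int Gu^3=\|u\|_{L^4}^4+O(A^4)+4\sigma\int Gu^3.\tag{5.1}$$
Here we used that the terms with $abc=0$ contribute at most $3A^4$ to $\int u^4$.

We claim that $\|G\|_{L^\infty}\le CA^3$. The sawtooth function $\eta(y)=\sum_{k\ne0}k^{-1}e^{-iky}$ is bounded. If the sum defining $G$ is extended to all terms with $ab\ne0$, it equals
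$$\iint\eta(y)\eta(y')\,u(x+y)\,u(x+y')\,u(x+y+y')\,dy\,dy',$$
which is $O(A^3)$. The added terms have $c=0$, and they are bounded by
$$\sum_{k_1}|\hat u_{k_1}|^2\sum_{k_3\ne\pm k_1}\frac{|\hat u_{k_3}|}{|k_3+k_1||k_3-k_1|}\le CA^3.$$
This proves the claim.

By Young's inequality, $4|\int Gu^3|\le\frac12\|u\|_{L^4}^4+CA^{12}$. Integrating (5.1) in time proves the lemma, and with it Theorem 1.1. ∎

## 6. Proof of Theorem 1.3

Let $q\in L^1(\mathbb T)$, let $w$ be a primitive of $q$, and put $q_*=\int_0^{2\pi}q\,dx$. Let $X$ solve $X_x=\lambda SX$ with $X(0)=I$. Define the discriminant
$$\Delta(\lambda;q)=\operatorname{tr}\big(e^{q_*J}X(2\pi)\big).$$
Adding a constant to $w$ conjugates $S$ and $X$ by a diagonal matrix. So $\Delta$ does not depend on the choice of primitive. It is continuous in $q\in L^1(\mathbb T)$. Note also that
$$S(x+2\pi)=e^{-q_*J}S(x)e^{q_*J},\tag{6.1}$$
and that $V$ satisfies the same relation when $q$ is smooth.

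**Step 1: the discriminant is conserved.** Let $u$ be as in the theorem. Then $q_*$ is independent of $t$. The identities (2.2) and (2.3) did not use (U). Apply (2.3) to $w^\varepsilon$ with $Y=X$, omitting superscripts on the matrices. Since $K(0)=-V(0)$,
$$X_t(2\pi)=V(2\pi)X(2\pi)-X(2\pi)V(0)+2\lambda X(2\pi)\int_0^{2\pi}R^\varepsilon X^{-1}SJX\,dx.$$
Multiply by $e^{q_*J}$ and take the trace. The first two terms cancel by (6.1), leaving
$$\frac d{dt}\Delta(\lambda;q^\varepsilon(t))=2\lambda\int_0^{2\pi}R^\varepsilon\operatorname{tr}\big(e^{q_*J}X(2\pi)X^{-1}SJX\big)\,dx.$$

The trace in the integrand is unchanged if $w^\varepsilon(t,x)$ is replaced by $w^\varepsilon(t,x)-w^\varepsilon(t,0)$. After this replacement, $S$ is bounded on $[0,2\pi]$, uniformly in $t$ and $\varepsilon$. For $\sigma=1$ this follows from (1.2). For $\sigma=-1$ it holds because $w^\varepsilon$ is purely imaginary. Gronwall's inequality then bounds $X^{\pm1}$, so
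$$\Big|\frac d{dt}\Delta(\lambda;q^\varepsilon(t))\Big|\le C_\lambda\|R^\varepsilon(t)\|_{L^1(\mathbb T)}.$$
Integrate in time and let $\varepsilon\to0$, using (2.2). We find that, for every $\lambda$, the value $\Delta(\lambda;q(t))$ is constant on
$$\mathcal G=\{t\in[0,T]:u(t)\in L^2(\mathbb T)\}.$$
This set has full measure, since $u\in L^3_{t,x}$.

**Step 2: the discriminant determines the $L^2$ norm.** Fix $q\in L^2(\mathbb T)$. Its primitive is uniformly continuous, so Lemmas 3.1 and 3.2 apply for large $\lambda>0$.

By (6.1), $e^{q_*J}\phi_+(\cdot+2\pi)$ is a solution with slope $m_+(\cdot+2\pi)$. The uniqueness in Lemma 3.1(a) shows that $m_+$ is periodic. It also shows that $e^{q_*J}X(2\pi)$ has the eigenvalue $e^\gamma$, where
$$\gamma=\int_0^{2\pi}(q+\lambda m_+)\,dx.$$
By (3.3) and Lemma 3.2,
$$\gamma=2\pi\lambda+\frac\lambda2\int_0^{2\pi}\frac{(m_+-1)^2}{m_+}\,dx=2\pi\lambda+\frac1{2\lambda}\Big(\int_0^{2\pi}q^2\,dx+o(1)\Big).$$
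The matrix has determinant $1$, so $\Delta=e^\gamma+e^{-\gamma}$. Therefore
$$\int_0^{2\pi}q^2\,dx=\lim_{\lambda\to+\infty}2\lambda\big(e^{-2\pi\lambda}\Delta(\lambda;q)-1\big).$$

**Step 3: conclusion.** Since $q^2=\sigma u^2$, Steps 1 and 2 show that $\|u(t)\|_{L^2}$ is constant on $\mathcal G$. By weak continuity, $u(t)$ is bounded in $L^2(\mathbb T)$ for all $t\in[0,T]$, including $t=0$. Theorem 1.1 with $s=0$ now identifies $u$ with the solution given by (F1). ∎
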